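\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\title{Doubly-periodic instantons from instantons on $\mathbb{R}^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\pfend}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb{R}} \newcommand{\C}{\mathbb{C}} \newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}} \newcommand{\db}{\overline{\partial}}
\newcommand{\MM}{\mathcal{M}} \newcommand{\hh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr} \DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad} \DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\rk}{rk}
\newtheorem{thm}{Theorem} \newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition} \newtheorem{cor}[thm]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We classify the irreducible finite energy instantons on $T^2\times\R^2$, for
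every compact semisimple gauge group, by regarding this space as
$\C^*\times\C^*$. For a simple, simply connected group and generic holonomy at
infinity, they are parametrised by torus quotients of explicit subvarieties of
the moduli space of ordinary instantons on $\R^4$.
\end{abstract}

\section{Introduction}

Instantons on $\R^4$ are classified by algebraic geometry. By a theorem of
Donaldson \cite{D1}, extended to all gauge groups by Bando \cite{Ba}, the framed
instantons of charge $k$ are the points of a variety $\MM_k$ of framed
holomorphic bundles. The purpose of this paper is to show that {\em the same
variety} classifies the instantons which are periodic in two directions.

Let $T$ be a flat 2-torus, let $X=T\times\C$, and put $r=|w|$, where $w$ is the
coordinate on $\C$. Let $G$ be a compact connected semisimple group, with
complexification $G_c$. An {\em instanton} will mean an anti-self-dual
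$G$-connection on $X$ with square integrable curvature. It is {\em irreducible}
if its adjoint bundle has no nonzero parallel section. As $r\to\infty$, its
holonomy along $T$ tends to a homomorphism $\rho:\pi_1(T)\to G$, defined up to
conjugacy and called the {\em asymptotic state}.

For $SU(2)$ and quadratic curvature decay, Jardim \cite{J1,J2} converted these
instantons into singular solutions of Hitchin's equations on the dual torus,
and Biquard and Jardim \cite{BJ} related them to parabolic bundles on
$T\times\PP^1$. Mochizuki \cite{M1} extended both correspondences to all unitary
instantons of finite energy. For other groups the moduli spaces appear in
physics, as spaces of vacua of affine quiver gauge theories \cite{K,NP}.

The correspondences just quoted use the product complex structure of $X$.
Mochizuki \cite[\S1.1.4]{M1} points out that an infinite dimensional Stokes
phenomenon appears over the twistor space, and leaves the other complex
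structures for future study. These are the ones that we use. Apart from the
product structure and its conjugate, each of them identifies $X$ with
$\C^*\times\C^*$. We compactify it to $Y=\PP^1\times\PP^1$, with coordinates
$(x,y)$, by adding the lines
\[ D_1=\{x=0\},\quad D_2=\{y=0\},\quad D_3=\{x=\infty\},\quad D_4=\{y=\infty\}. \]

Suppose for the moment that $G$ is simple and simply connected. Fix a maximal
torus $H$ with Lie algebra $\hh$, and opposite Borel subgroups $B=H_cN$ and
$B^-=H_cN^-$. We realise $\MM_k$ as the moduli space of $G_c$-bundles $E\to Y$
with $c_2=k$, trivialised over $D_1\cup D_2$. It is smooth of dimension
$2h^\vee k$, where $h^\vee$ is the dual Coxeter number \cite{At,BFG}. If $E$ is
also trivial on $D_3$ and $D_4$, the framing extends to trivialisations $f_3$
and $f_4$ over these lines. At their common point $f_3=f_4\cdot\hol(E)$, with
$\hol(E)\in G_c$. Let $\MM_k^\circ$ be the open set where this holonomy is
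defined and lies in $N^-H_cN$, and let
\[ \mu:\MM_k^\circ\to H_c \]
be its middle factor. The torus $H_c$ acts on the framing and preserves $\mu$.

For $\nu$ in the Weyl orbit of a fundamental weight, let $v_\nu$ be a vector of
weight $\nu$ in the corresponding fundamental representation. Given
$\beta\in i\hh$, call $E$ {\em $\beta$-stable} if $\nu(\beta)>0$ whenever the
constant section $v_\nu$ of the associated bundle over $D_1\cup D_2$ extends
holomorphically to $Y$.

Finally, fix a basis $\gamma_1,\gamma_2$ of $\pi_1(T)$, and call $\rho$
{\em generic} if $\rho(\gamma_1)$ and $\rho(\gamma_2)$ are regular elements. We
shall see that an instanton with generic asymptotic state agrees up to
$O(r^{-2})$ with an explicit abelian model, which depends on
{\em asymptotic parameters} $t\in H_c$ and $\beta\in i\hh$. For $SU(2)$, these
take the place of the limiting holonomy and the residue of \cite{BJ}. The
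{\em charge} is the energy, in units of the basic instanton on $\R^4$.

\begin{thm}\label{main}
Let $G$ be simple and simply connected, and let $\rho$ be generic. There is a
bijection between:
\begin{itemize}
\item gauge equivalence classes of irreducible instantons on $X$ with charge
$k$, asymptotic state $\rho$ and asymptotic parameters $(t,\beta)$;
\item $H_c$-orbits of $\beta$-stable points of $\mu^{-1}(t)\subset\MM_k$.
\end{itemize}
If $t^\nu\neq1$ for all the weights $\nu$ above, every point of $\mu^{-1}(t)$
is $\beta$-stable.
\end{thm}

Notice that the second set depends neither on the periods nor on $\rho$. We
deduce this theorem from one with no genericity hypothesis, whose terms are
defined in section \ref{holo}. A {\em Stokes bundle} is a kind of parabolic
bundle on $Y$, and an {\em end} for it is a germ of a solution of Hitchin's
equations at the single point $w=\infty$.

\begin{thm}\label{general}
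Let $G$ be any compact connected semisimple group and $\rho:\pi_1(T)\to G$ any
homomorphism. There is a bijection between:
\begin{itemize}
\item gauge equivalence classes of irreducible instantons on $X$ with
asymptotic state $\rho$;
\item isomorphism classes of stable pairs consisting of a Stokes bundle of type
$\rho$ and an end.
\end{itemize}
\end{thm}

The paper is organised as follows. Section \ref{prelim} collects the analytic
tools. The central step is in section \ref{ext}: on half-planes, an instanton
is holomorphically isomorphic to its flat limit. Sections \ref{holo} and
\ref{inv} construct the map of theorem \ref{general} and its inverse, and
section \ref{generic} proves theorem \ref{main}. In section \ref{adhm} we
obtain an ADHM description by finite matrices for $SU(n)$, and the existence of
irreducible instantons of every positive charge for every simple, simply
connected group.

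Several ideas are borrowed. Extending bundles by $L^2$ estimates goes back to
Cornalba and Griffiths \cite{CG}, and the existence proof follows the scheme of
Simpson \cite{S1} and Mochizuki \cite{M2}. The factorisation of $\hol(E)$ is
the one that Boalch \cite{Bo} attaches to a pole of order two. For periodic
monopoles, a parallel description by spaces of rational maps has been proposed
in \cite{FKRD,FMP}.

%--------------------------------------------------------------------

\section{Asymptotic states and the flat model}\label{prelim}

Choose a complex structure in the twistor sphere of $X$, other than the product
one and its conjugate. Then $T$ is totally real, so there are linear
holomorphic coordinates $\zeta_1,\zeta_2$ on the universal cover such that
$\gamma_j$ adds $2\pi i$ to $\zeta_j$ and fixes the other coordinate. Put
$x=e^{-\zeta_1}$, $y=e^{-\zeta_2}$ and $u_j={\rm Re}\,\zeta_j$. Then
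$u=(u_1,u_2)$ is a real linear coordinate system on the $w$-plane, and we write
$T_u$ for the torus over $u$. Put also $\zeta_{j+2}=-\zeta_j$ and
$u_{j+2}=-u_j$, with $j\in\Z/4$. We use the {\em half-planes} and {\em sectors}
\[ \Omega_j=\{u_j>R\},\qquad S_j=\{u_j>|u|/2>R\}, \]
regarded as subsets of $X$. The number $R$ will be increased without comment.
The sectors cover the complement of a compact set, and only consecutive ones
meet.

\subsection{Hermitian-Einstein metrics}

Fix an embedding $G\subset SU(V)$, $V=\C^n$. Traces and norms are taken in $V$
unless another representation is in use. If $E$ is a holomorphic $G_c$-bundle
and $W$ a representation, $W(E)$ denotes the associated bundle. A {\em metric}
on $E$ is a reduction to $G$. Anti-self-dual connections are the Chern
connections of the {\em Hermitian-Einstein} (HE) metrics, those with
$\Lambda F_h=0$.

For two metrics $h$ and $h'=he^\eta$, put $\delta(h,h')=\log(n^{-1}\tr e^\eta)$,
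so that $0\le\delta\le|\eta|\le C(1+\delta)$. They are {\em comparable} if
$\eta$ is bounded. Let $\Delta=2i\Lambda\partial\db$ be the Laplacian. We use
four known facts.

\begin{itemize}
\item[(F1)] \cite[Lemma 3.1]{S1} Put
$\phi=|\Lambda F_h|_h+|\Lambda F_{h'}|_{h'}$. Then
$\Delta\delta(h,h')\ge-C\phi$. For comparable metrics,
$\Delta\tr e^\eta\ge c|\nabla_he^\eta|^2-C\phi$ with $c>0$.
\item[(F2)] \cite{D2} On a compact connected K\"ahler manifold with nonempty
boundary, there is a unique HE metric with given boundary values. This applies
to $G_c$-bundles, since the heat flow used in \cite{D2} preserves reductions to
$G$.
\item[(F3)] \cite[Proposition 1]{BS}, \cite[Appendix C]{JW} If $h$ is a HE
metric on the trivial bundle over a ball of radius $a$ in $\C^2$, and
$M^{-1}\le h\le M$, then its derivatives of order $l$ at the centre are at most
$C(M,l)a^{-l}$.
\item[(F4)] A subharmonic function on $X$ which is bounded above is constant.
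\end{itemize}

We call a metric on a flat bundle {\em slow} if $|h^{-1}dh|_h\to0$ as
$r\to\infty$, the derivative being taken in flat frames.

\begin{lem}\label{slowlem}
Over $\{r>R\}$, a HE metric which is comparable to a slow metric is slow. The
same holds over a sector, after narrowing it slightly.
\end{lem}

\pf Take a flat frame which is orthonormal for the slow metric at a distant
point. In this frame both metrics are uniformly bounded above and below on a
ball of the universal cover, whose radius tends to infinity with the point.
Apply (F3). \pfend

\subsection{Asymptotic states}

The only result about doubly-periodic instantons that we import is the
following theorem of Mochizuki \cite[\S1.1.3]{M1}: {\em a unitary instanton of
finite energy on $X$ satisfies}
\begin{equation}\label{decay}
|F_A|=O(r^{-1-\kappa})\quad\mbox{for some }0<\kappa<1.
\end{equation}
It applies to $G$-instantons through $V$. By (\ref{decay}), the holonomies along
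$\gamma_1,\gamma_2$ converge on each ray to a commuting pair, and they vary by
$O(r^{-\kappa})$ under parallel transport around a large circle. Hence $\rho$
exists.

Let $E_\rho\to X$ be the flat $G_c$-bundle with holonomy $\rho$, and $h_\rho$
its flat metric. By Uhlenbeck compactness, the translates of $A$ by points
tending to infinity converge to $E_\rho$, modulo gauge, smoothly on compact
subsets of $X$.

\subsection{The flat model}

We write $L_\lambda\to X$ for the flat unitary line bundle with holonomy
$\lambda$.

\begin{lem}\label{flat}
For each flat unitary vector bundle on $X$ there are $\eps,c>0$ with the
following property. Let $f$ be a holomorphic section which is
$O(e^{\eps|u|})$.
\begin{itemize}
\item[(i)] If $f$ is defined on $X$, it is parallel.
\item[(ii)] If $f$ is defined on $\Omega_j$, then in flat frames it depends only
on $\zeta_j$, and $f=f_\infty+O(e^{-cu_j})$.
\item[(iii)] If $f$ is defined on $\Omega_j\cap\Omega_{j+1}$, then
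$f=f_\infty+O(e^{-c\min(u_j,u_{j+1})})$.
\end{itemize}
Here $f_\infty$ is parallel, and the estimates hold with all derivatives after
increasing $R$. In particular $f$ is bounded.
\end{lem}

\pf We may assume that the bundle is $L_\lambda$. Then $f$ has a Laurent
expansion $\sum c_me^{\langle m,\zeta\rangle}$, where $m$ runs over a coset of
$\Z^2$ in $\R^2$, and $|c_m|e^{\langle m,u\rangle}\le\sup_{T_u}|f|$. Take $\eps$
smaller than every nonzero value of $|m_1|$ and $|m_2|$. If $c_m\ne0$, it
follows that $\langle m,\cdot\rangle\le0$ in each coordinate direction in which
the domain is unbounded. The three statements follow by summing geometric
series. \pfend

%--------------------------------------------------------------------

\section{Extensibility}\label{ext}

In this section $A$ is an instanton with asymptotic state $\rho$, and $(E,h)$
is the corresponding holomorphic bundle with its HE metric.

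\begin{prop}\label{frames}
For every $\eps>0$ there are $R$ and holomorphic isomorphisms of $G_c$-bundles
$s_j:E_\rho\to E$ over $\Omega_j$ such that
$|s_j|+|s_j^{-1}|=O(e^{\eps|u|})$.
\end{prop}

\pf We take $j=1$. It is enough to treat small $\eps$, and to obtain the
exponent $C\eps$ with $C$ independent of $\eps$.

Consider $\psi_0(u)=\eps|u|-M|u|^{1-\kappa}$. For large $|u|$, its Hessian has
radial eigenvalue $M\kappa(1-\kappa)|u|^{-1-\kappa}$ and angular eigenvalue at
least $\eps/(2|u|)$. Take $M$ large and then $R$ large. Then $\psi_0$ is
$\eps$-Lipschitz on $\Omega_1$, and by (\ref{decay}) the metric $he^{-\psi_0}$
on $V(E)$ is Nakano semipositive there. For $p=(p_1,0)$ with $p_1>R$, put
\[ \psi=\psi_0-\psi_0(p)+2\eps\sqrt{1+|u-p|^2}. \]
Thus $\eps|u-p|\le\psi\le3\eps|u-p|+2\eps$, and the last summand has Hessian at
least $2\eps(1+|u-p|)^{-3}$.

The domain $\Omega_1$ is Stein and its canonical bundle is flat. So the $L^2$
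estimate of H\"ormander and Demailly \cite{De} applies to
${\rm Hom}(V(E_\rho),V(E))$: for each compactly supported $\db$-closed
$(0,1)$-form $f$, there is $g$ with $\db g=f$ and
\begin{equation}\label{horm}
\int_{\Omega_1}|g|^2e^{-\psi}\le
C_\eps\int_{\Omega_1}|f|^2(1+|u-p|)^3e^{-\psi}.
\end{equation}

Given $a$, and for $p_1$ large, there is an isomorphism of $G$-bundles
$\iota$ from $E_\rho$ to $E$ over $\{|u-p|<a+2\}$ with $\nabla\iota$ as small as
we please. Let $\chi$ be a cut-off function equal to 1 for $|u-p|\le a$ and to
0 for $|u-p|\ge a+1$, and take $f=\db(\chi\iota)$. The right hand side of
(\ref{horm}) is at most $C_\eps(a^4e^{-\eps a}+\sup|\nabla\iota|^2)$. Choose $a$
large and then $p_1$ large. By interior estimates, the holomorphic section
$s=\chi\iota-g$ is as close as we please to $\iota$ on $T_p$. By the mean value
inequality, $|s|=O(e^{2\eps|u|})$ for $u_1>R+1$.

By lemma \ref{flat}(ii), $\det s$ is a bounded holomorphic function of $x$
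alone. It is close to 1 on $T_p$, hence on all of $\{u_1\ge p_1\}$ by the
maximum principle. We restrict to this region and divide $s$ by
$(\det s)^{1/n}$. Then $\det s=1$ and $|s^{-1}|=O(e^{C\eps|u|})$.

It remains to make $s$ respect the $G_c$-structures. Since $G_c$ is reductive,
it is the stabiliser of a vector $w_0$ in a representation $W_0$ of $SL(V)$.
The $G_c$-structure of $E$ is then a holomorphic section $w_E$ of $W_0(E)$, of
constant norm. The section $s^{-1}w_E$ of $W_0(E_\rho)$ takes values in the
orbit of $w_0$, is $O(e^{C\eps|u|})$, and is close to $w_0$ on $T_p$. As before,
it is close to $w_0$ on all of $\{u_1\ge p_1\}$. Let $\mathfrak{m}$ be a
$G$-invariant complement of $\mathfrak{g}_c$ in $\mathfrak{sl}(V)$. The map
$b\mapsto e^bw_0$ from $\mathfrak{m}$ to the orbit is a $G$-equivariant
biholomorphism near 0. Hence $s^{-1}w_E=e^bw_0$ for a bounded holomorphic
section $b$ of $\mathfrak{m}(E_\rho)$, and we put $s_1=se^b$. \pfend

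From now on $\eps$ is fixed and small. Let $V=\bigoplus V_\lambda$ be the
decomposition into eigenspaces of $\rho$.

\begin{prop}\label{slow}
The metric $s_j^*h$ on $E_\rho$ is slow on $S_j$, and the subbundles
$V_\lambda$ become orthogonal for it as $r\to\infty$ in $S_j$.
\end{prop}

\pf Take $j=1$. A unit vector $v\in V_\lambda$ gives a holomorphic section
$\sigma=s_1v$ of $V(E)\otimes L_\lambda^{-1}$. Put
$m(u)=\log\sup_{T_u}|\sigma|^2$, so that $|m(u)|\le2\eps|u|+C$. The function
$\log|\sigma|^2+\psi_0$ is plurisubharmonic, and therefore $m+\psi_0$ is convex.

If $p\in S_1$ is far away, the disc of radius $|p|/4$ about $p$ lies in the
half-plane, and $|m+\psi_0|\le4\eps|p|$ on it. By convexity, $m$ is
$C\eps$-Lipschitz on the disc of radius $|p|/8$, where $C$ is an absolute
constant. This holds uniformly in $v$.

Now let $p_i\to\infty$ in $S_1$, and let $v_i\in V_\lambda$ be any nonzero
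vectors. Scale $s_1v_i$ to have supremum 1 on $T_{p_i}$, and translate $p_i$ to
the origin. A subsequence converges smoothly on compact sets to a nonzero
holomorphic section of $V(E_\rho)\otimes L_\lambda^{-1}$ over $X$, which is
$O(e^{C\eps|u|})$. By lemma \ref{flat}(i) this limit is parallel, so it lies in
$V_\lambda$.

Consequently $|\nabla_A\sigma|=o(|\sigma|)$ on $S_1$, uniformly in $v$, and
sections belonging to different $\lambda$ become orthogonal. Adding components,
we get $|\nabla_A(s_1v)|=o(|s_1v|)$ uniformly for all local parallel sections
$v$ of $V(E_\rho)$. Hence $d|s_1v|^2=o(|s_1v|^2)$, as required. \pfend

%--------------------------------------------------------------------

\section{Holomorphic version}\label{holo}

\paragraph{Stokes bundles.}
A {\em Stokes bundle of type $\rho$} is a holomorphic $G_c$-bundle $E\to X$
together with holomorphic isomorphisms $s_j:E_\rho\to E$ over $\Omega_j$,
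called {\em frames}, such that each $g_j=s_j^{-1}s_{j+1}$ is bounded for
$h_\rho$. Two systems of frames are identified if they differ by bounded
automorphisms of $E_\rho$, after increasing $R$.

By proposition \ref{frames} and lemma \ref{flat}(iii), an instanton defines a
Stokes bundle. By lemma \ref{flat}(ii), all systems of frames with small
exponential growth define the same one.

Stokes bundles are algebraic in nature. For any $W$, the sections of $W(E)$
which are bounded in the frames form a locally free sheaf on $Y$, as one sees
from the Laurent expansions. For example, if $\rho$ is trivial, a Stokes bundle
is just a $G_c$-bundle on $Y$ which is trivial on each $D_j$.

\paragraph{The limiting bundle.}
By lemma \ref{flat}(iii), on $S_j\cap S_{j+1}$ we have
\[ g_j=e^{b_j}\ell_j,\qquad b_j=O(e^{-cr})\mbox{ with all derivatives}, \]
where $\ell_j\in G_c$ is a constant which centralises $\rho$. Glue four copies
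of $E_\rho$ over the sectors by means of the $\ell_j$. This gives a flat bundle
$\hat E$ near infinity. Define a smooth isomorphism $\Theta:\hat E\to E$ as
follows. Away from the overlaps it is $s_j$. On $S_j\cap S_{j+1}$ it is
$s_je^{\chi b_j}$ in the $j$-th chart, where $\chi$ is a function of the polar
angle which passes from 0 to 1.

In each chart, a slow metric on $\hat E$ is within a factor $e^{o(r)}$ of
$h_\rho$. So the words ``exponentially small'' have the same meaning for both
metrics. A change of frames changes $\hat E$ by a flat isomorphism, and
$\Theta$ by an exponentially small amount.

\paragraph{Ends and stability.}
Call a metric on $\hat E$ {\em invariant} if it is parallel along the tori
$T_u$. An {\em end} for $E$ is a comparability class of invariant slow HE
metrics $\hat h$ on $\hat E$, defined for large $r$.

By dimensional reduction \cite{H}, such a metric is a solution of Hitchin's
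equations near $w=\infty$, with structure group the centraliser of $\rho$,
whose Higgs field tends to zero. These germs are the subject of the local
theory of harmonic bundles on curves \cite{S2,BB}, which we shall not need.

Given an end, let $h_0$ be a metric on $E$ which equals $\Theta_*\hat h$ near
infinity, and let $F_0$ be its curvature. The comparability class of $h_0$ is
well defined. An isomorphism of pairs $(E,\hat h)$ is an isomorphism of Stokes
bundles which preserves this class.

For each fundamental weight, let $\varpi$ be its least positive multiple which
is a weight of $G$. Let $W_\varpi$ be the corresponding irreducible
representation, and $C_\varpi\subset W_\varpi$ the closure of the $G_c$-orbit
of a highest weight vector. The pair $(E,\hat h)$ is {\em stable} if no bundle
$W_\varpi(E)\otimes L_\lambda$ has a nonzero holomorphic section which takes
values in $C_\varpi$ and is bounded for $h_0$.

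\begin{lem}\label{initial}
We have $\Lambda F_0=O(e^{-cr})$ and $F_0\in L^2$.
\end{lem}

\pf Under $\Theta$, the holomorphic structures of $\hat E$ and $E$ differ by a
form which is exponentially small with its derivatives. As $\hat h$ is slow,
$F_0-F_{\hat h}$ is exponentially small.

On the universal cover, the connection of $\hat h$ is invariant under the
translations along $T$. Let $\varphi_1,\varphi_2$ be its components in
orthonormal directions along $T$, in an invariant unitary gauge. The Yang-Mills
and anti-self-duality equations give
\[ \tfrac12\Delta|\varphi|^2=|\nabla\varphi|^2+2|[\varphi_1,\varphi_2]|^2
=|F_{\hat h}|^2, \]
where $\nabla$ is taken in the $w$-plane. Since $\hat h$ is slow, $|\varphi|$ is
bounded. The circle average of $|\varphi|^2$ is thus a bounded convex function
of $\log r$, and so $\Delta|\varphi|^2$ is integrable. \pfend

\begin{prop}\label{forward}
Let $(E,h)$ be an instanton. There is a unique end such that $h_0$ is
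comparable to $h$. If the instanton is irreducible, the pair is stable, and $h$
is the only HE metric comparable to $h_0$.
\end{prop}

\pf By proposition \ref{slow}, $h'=\Theta^*h$ is a slow metric on $\hat E$, and
$\Lambda F_{h'}=O(e^{-cr})$. The translations along $T$ lift to $\hat E$ by
parallel transport, and the closure of the resulting group is a compact group
$K$. Bounded translations move $h'$ by a bounded amount, because $h'$ is slow.
Lattice translations act by unit scalars on the almost orthogonal subbundles
$V_\lambda$. Hence the whole $K$-orbit of $h'$ is uniformly comparable to $h'$.
Its centre of mass, taken in the nonpositively curved fibres $G_c/G$, is a
smooth invariant metric $h''$ comparable to $h'$.

Let $\hat h_i$ be the HE metric on $\{R\le r\le R_i\}$ with boundary values
$h''$, where $R_i\to\infty$. It is invariant, by uniqueness in (F2). By (F1),
the function $\delta(h',\hat h_i)+e^{-cr/2}$ is subharmonic if $R$ is large. It
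is therefore bounded independently of $i$. By (F3), a subsequence converges to
an invariant HE metric $\hat h$ comparable to $h'$, and $\hat h$ is slow by
lemma \ref{slowlem}. The uniqueness of the end is clear.

Suppose that the instanton is irreducible. A bounded holomorphic section
$\sigma$ of $W_\varpi(E)\otimes L_\lambda$ satisfies
$\Delta|\sigma|^2=2|\nabla\sigma|^2$, so it is parallel by (F4). The moment map
of $W_\varpi$ does not vanish on $C_\varpi\setminus\{0\}$. Thus a nonzero
$\sigma$ with values in $C_\varpi$ would give a nonzero parallel section of the
adjoint bundle. This proves stability. Finally, if $he^\eta$ is HE and $\eta$
is bounded, then $\eta$ is parallel by (F1) and (F4), so $\eta=0$. \pfend

%--------------------------------------------------------------------

\section{Proof of inversion}\label{inv}

Proposition \ref{forward} gives an injective map from irreducible instantons to
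stable pairs. We now fix a pair $(E,\hat h)$ and prove that it is in the image
if it is stable. First we show that a destabilising line bundle is always
generated by a bounded section.

\begin{lem}\label{line}
Let $\mathcal{L}\to W(E)$ be a holomorphic map from a line bundle, with isolated
zeros. Let $\Pi$ be the $h_0$-orthogonal projection onto its image. Suppose that
$\db\Pi\in L^2$ and
\[ \deg\mathcal{L}:=\int_X\big(\tr(\Pi\,i\Lambda F_0)-|\db\Pi|^2\big)\ge0. \]
Then $\mathcal{L}\simeq L_\lambda^{-1}$ for some $\lambda$, in such a way that
the resulting section of $W(E)\otimes L_\lambda$ is bounded.
\end{lem}

\pf Let $e$ be a local generator of $\mathcal{L}$, with its norm taken in
$W(E)$. The current $i\partial\db\log|e|^2$ is globally defined and has no mass
at the zeros, since we are on a surface. By the curvature formula for a
subbundle, it is $O(|F_0|+|\db\Pi|^2)$, and
\[ \Delta\log|e|^2=f:=2|\db\Pi|^2-2\tr(\Pi\,i\Lambda F_0). \]

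Let $\Gamma$ be the fundamental solution of $\Delta$ on $X$. It tends to
$-\infty$ at the origin, and at infinity it equals $c_0\log r$ up to
exponentially small terms, where $c_0>0$. Put
\[ g(p)=\int_X\big(\Gamma(p-q)-c_0\log(1+r(q))\big)f(q)\,dq, \]
which converges in $L^1_{loc}$. The kernel is at most $c_0\log(1+r(p))+C$. The
first summand of $f$ is nonnegative, and the second is bounded and decays
exponentially. Estimating them separately, we obtain
\[ g\le c_0\log(1+r)\int_Xf+C\le C. \]

The local functions $\log|e|^2-g$ are harmonic. So the coefficients of the
global form $\partial\db(\log|e|^2-g)$ are harmonic functions on $X$. Their
values at $p$ are their averages against a fixed radial bump function centred
at $p$. These averages tend to zero as $p\to\infty$: for $\log|e|^2$ because
$F_0$ and $\db\Pi$ are in $L^2$, and for $g$ by dominated convergence. Hence the
form vanishes.

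Thus $|e|^2e^{-g}$ is a smooth flat metric on $\mathcal{L}$, which identifies it
with some $L_\lambda^{-1}$. The resulting section has squared norm $e^g$.
\pfend

\begin{prop}\label{exist}
If $(E,\hat h)$ is stable, there is a HE metric $h$ comparable to $h_0$.
\end{prop}

\pf Let $h_i=h_0e^{\eta_i}$ be the HE metric on $\{r\le R_i\}$ with boundary
values $h_0$, where $R_i\to\infty$, and put $m_i=\sup|\eta_i|$. If $m_i$ has a
bounded subsequence, we conclude by (F3). Suppose then that $m_i\to\infty$, and
put $\tau_i=\eta_i/m_i$.

For a fixed large $R$, the function $\delta(h_0,h_i)+e^{-cr/2}$ is subharmonic
where $r\ge R$, and its Laplacian is uniformly bounded below elsewhere. The
maximum principle and the mean value inequality give
\begin{equation}\label{nonzero}
m_i\le C\Big(1+\int_{r\le R+1}|\eta_i|\Big).
\end{equation}

Now pair the equation $i\Lambda F_0+i\Lambda\db(e^{-\eta_i}\partial_0e^{\eta_i})=0$
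with $\tau_i$ and integrate by parts. Writing $\Psi_m(a)=(e^{ma}-1)/a$, we find
\begin{equation}\label{ident}
\int\tr(\tau_i\,i\Lambda F_0)+
\int\langle\Psi_{m_i}(\ad\tau_i)\db\tau_i,\db\tau_i\rangle=0.
\end{equation}
The function $\Psi_m(a)$ is positive and increases with $m$. As $m\to\infty$ it
tends to $1/|a|$ if $a<0$, and to $+\infty$ otherwise. Since $|\tau_i|\le1$ and
$\Lambda F_0\in L^1$, the forms $\db\tau_i$ are bounded in $L^2$. So are the
$\nabla\tau_i$, as $\tau_i$ is self-adjoint.

A subsequence therefore converges, weakly in $L^2_{1,loc}$ and almost
everywhere, to a self-adjoint section $\tau$ of the adjoint bundle. By
(\ref{nonzero}), $\tau\ne0$. In (\ref{ident}), replace $m_i$ by a fixed $m$, use
lower semicontinuity, and let $m\to\infty$. We find that $\db\tau$ lies almost
everywhere in the negative eigenspaces of $\ad\tau$. Write $\db\tau=[b,\tau]$,
with $b=\sum_{a<0}b_a$ in these eigenspaces. The second integrand tends to
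$\sum|a||b_a|^2=-\tr(\tau[b,b^*])$, where the form indices are contracted. So
\begin{equation}\label{ineq}
\int_X\tr\big(\tau\,(i\Lambda F_0-[b,b^*])\big)\le0.
\end{equation}

The real invariant polynomials of $\tau$ are killed by $\db$, so they are
constant. Thus $-\tau$ is almost everywhere conjugate to a fixed nonzero
element $\sum c_\varpi\varpi$ with $c_\varpi\ge0$. Here weights are identified
with Lie algebra elements by the trace form. When $c_\varpi>0$, the lowest
eigenspace of $\tau$ in $W_\varpi(E)$ is a line in $C_\varpi$. Let $\Pi_\varpi$
be the projection onto it.

This projection is a smooth equivariant function of $\tau$, and
$b\Pi_\varpi=0$. Hence $\db\Pi_\varpi=[b,\Pi_\varpi]=-\Pi_\varpi b$ is in $L^2$,
and
\[ (1-\Pi_\varpi)\db\Pi_\varpi=0,\qquad
|\db\Pi_\varpi|^2=\tr(\Pi_\varpi[b,b^*]). \]
By the regularity theorem of Uhlenbeck and Yau \cite{UY}, an $L^2_{1,loc}$
orthogonal projection satisfying the first equation comes from a saturated
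coherent subsheaf. Here this is a line bundle $\mathcal{L}_\varpi$ as in lemma
\ref{line}.

For every section $z$ of the adjoint bundle we have
$-\tr(\tau z)=\sum c_\varpi\tr(\Pi_\varpi z)$. So (\ref{ineq}) says that
$\sum c_\varpi\deg\mathcal{L}_\varpi\ge0$. One of the degrees is nonnegative,
and lemma \ref{line} contradicts stability. \pfend

\paragraph{Completing the proof of theorem \ref{general}.}
Let $h=h_0e^\eta$ be the metric just constructed. The metric $s_j^*h_0$ is slow
on $S_j$. By lemma \ref{slowlem}, so is $s_j^*h$ on a slightly narrower sector.
In particular the difference $a=e^{-\eta}\partial_0e^\eta$ of the two Chern
connections is bounded.

Integrate the second inequality of (F1) against cut-off functions
$\chi(r/R_i)$, whose Laplacians are bounded in $L^1$. This gives $a\in L^2$.
Moreover $a$ solves the elliptic system $\Lambda\db a=-\Lambda F_0$,
$\partial_0a=-a\wedge a$. Summing interior estimates over unit balls, we get
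$\nabla a\in L^2$. So $F_h=F_0+\db a$ is in $L^2$, and $h$ is an instanton. The
transgression form between the two connections is integrable, whence also
\begin{equation}\label{energy}
\int_X\tr(F_h\wedge F_h)=\int_X\tr(F_0\wedge F_0).
\end{equation}

Since $s_j^*h$ is slow and comparable to an invariant metric, the holonomy of
$h$ along a distant torus is, in an orthonormal frame, within $o(1)$ of
$g\rho g^{-1}$ with $g\in G_c$ bounded. So the asymptotic state is conjugate to
$\rho$ in $G_c$, and hence in $G$ by polar decomposition. The $s_j^{\pm1}$ are
$e^{o(r)}$ for $h$ on the sectors, and so on the half-planes, because the $g_j$
are bounded. Therefore the pair associated with $h$ is $(E,\hat h)$.

Finally, a nonzero parallel section of the adjoint bundle would define, as in
the last proof, a parallel line bundle in some $C_\varpi$. Its curvature is a
harmonic $L^2$ form on $X$, hence zero. We would obtain a parallel section of
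some $W_\varpi(E)\otimes L_\lambda$ with values in $C_\varpi$, contrary to
stability. So the instanton is irreducible. \pfend

%--------------------------------------------------------------------

\section{Generic asymptotic states}\label{generic}

Assume now that $G$ is simple and simply connected and that $\rho$ is generic.
After conjugation, $\rho(\gamma_j)=\exp(-2\pi i\xi_j)$, where $\xi_j\in i\hh$ and
$0<|\alpha(\xi_j)|<1$ for all roots $\alpha$. The centraliser of each
$\rho(\gamma_j)$ in $G_c$ is $H_c$. Put $\xi_{j+2}=-\xi_j$, and let $B_j$ be the
Borel subgroup whose roots satisfy $\alpha(\xi_j)<0$. Using the Weyl group we
arrange that $B_2=B$ and $B_4=B^-$. We identify $E_\rho$ with the trivial
holomorphic bundle, with norm $|e^{\xi_1u_1+\xi_2u_2}v|$.

\subsection{Framed bundles}

\begin{lem}\label{aut}
For $R$ large, the bounded holomorphic automorphisms $g$ of $E_\rho$ are the
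following.
\begin{itemize}
\item[(i)] Over $\Omega_1$: the holomorphic maps $g(x)$ from the disc to $H_c$.
\item[(ii)] Over $\Omega_1\cap\Omega_2$: the holomorphic maps from the bidisc to
$G_c$ with $g(0,y)\in B_1$ and $g(x,0)\in B_2$. The limit $g_\infty$ is the
$H_c$-component of $g(0,0)$.
\end{itemize}
The same holds at the other sides and corners.
\end{lem}

\pf In case (i), $g$ is independent of $\zeta_2$ in flat frames, by lemma
\ref{flat}. So it commutes with $\rho(\gamma_2)$ and takes values in $H_c$.

For (ii), a holomorphic section $b$ of the adjoint bundle is bounded if and
only if its Cartan component and all the functions
$|b_\alpha||x|^{-\alpha(\xi_1)}|y|^{-\alpha(\xi_2)}$ are bounded. Since
$0<|\alpha(\xi_j)|<1$, this means that $b$ extends to the bidisc, with values in
the Lie algebra of $B_j$ along $D_j$. A bounded $g$ has the form $g_\infty e^b$
with $b$ bounded and $b_\infty=0$, by lemma \ref{flat}(iii). Conversely, a map
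as in (ii) has the form $g(0,0)e^b$ with $b$ bounded, and the constants in
$B_1\cap B_2$ are bounded. \pfend

\begin{prop}\label{framed}
The isomorphism classes of Stokes bundles of type $\rho$ are in bijection with
$\coprod_k\MM_k^\circ/H_c$. The monodromy of $\hat E$ around a large circle,
oriented from $S_1$ to $S_2$, is $\mu(E)$.
\end{prop}

\pf Let $U_j\supset\Omega_j$ be the evident neighbourhood of $D_j$ in $Y$, the
product of a disc with $\PP^1$. By lemma \ref{aut}, the frames extend $E$ to a
bundle on $Y$, trivialised on each $U_j$. It is algebraic by GAGA. On $D_j$ it
has a constant Borel reduction, or {\em flag}, $\mathcal{F}_j=s_jB_j$. The
bundle and the flags are independent of the choice of frames. At each corner,
$(\mathcal{F}_j,\mathcal{F}_{j+1})$ has the same relative position as
$(B_j,B_{j+1})$.

We use a standard property of the Bruhat decomposition. Since $B_{j-1}$ and
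$B_{j+1}$ are opposite, the lengths of the relative positions of
$(B_{j-1},B_j)$ and $(B_j,B_{j+1})$ add up to the maximal length. Hence any
triple of flags in these two relative positions is conjugate to
$(B_{j-1},B_j,B_{j+1})$. Moreover, any opposite pair has a unique middle term
completing it to such a triple.

Conversely, suppose given a bundle on $Y$, trivial on each $D_j$, with constant
flags in these relative positions. It is trivial on $U_j$ for $R$ large. By the
property just stated, there is a trivialisation $s_j$ over $U_j$ which takes
$B_l$ to $\mathcal{F}_l$ along $D_l$ for $l=j-1,j,j+1$. Indeed, one arranges
this first on $D_j$, and then on nearby parallel lines, on which
$\mathcal{F}_{j\pm1}$ remain opposite. It is unique up to a holomorphic map from
the disc to $H_c$. By lemma \ref{aut} these frames define a Stokes bundle, and
the two constructions are mutually inverse.

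By the same property, the four flags amount to a pair
$\mathcal{F}_2,\mathcal{F}_4$ which are opposite when compared along $D_1$, and
also along $D_3$. The first condition says that there is a framing $f$ over
$D_1\cup D_2$, unique up to $H_c$, with $\mathcal{F}_2=fB$ and
$\mathcal{F}_4=f_4B^-$. The second then says that
$\hol(E)=n_-\mu(E)n_+\in N^-H_cN$. This proves the first assertion.

We may take the restrictions of $s_1,\dots,s_4$ to $D_1,\dots,D_4$ to be
\[ f,\qquad fn,\qquad f_3n_+^{-1}=f_4n_-\mu(E),\qquad f_4n', \]
for suitable $n\in N$ and $n'\in N^-$. Lemma \ref{aut}(ii) gives
$\ell_1=\ell_2=\ell_4=1$ and $\ell_3=\mu(E)^{-1}$. The monodromy is
$(\ell_1\ell_2\ell_3\ell_4)^{-1}=\mu(E)$. \pfend

\subsection{The asymptotic parameters}

Put $t=\mu(E)$, and write $t\in H\cdot\exp(2\pi\beta')$ with $\beta'\in i\hh$.
In flat frames, an invariant metric on $\hat E$ has the form $|e^\phi v|$, where
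$\phi(w)\in i\hh$ increases by $2\pi\beta'$ around the circle. It is HE if and
only if $\phi$ is harmonic, and slow if and only if $d\phi\to0$. Let $\vartheta$
be the polar angle of $w$, oriented as above. Then
\[ \phi=\beta\log r+\beta'\vartheta+O(1) \]
for a unique $\beta\in i\hh$. Hence {\em the ends for $E$ are parametrised by
$\beta\in i\hh$}. We represent each end by
$\phi=\beta\log r+\beta'\vartheta$, and denote its Chern connection by
$A_{t,\beta}$. This is the abelian model of the introduction.

\begin{lem}
An instanton whose pair has parameters $(t,\beta)$ is gauge equivalent to
$A_{t,\beta}+O(r^{-2})$ near infinity.
\end{lem}

\pf Write $\Theta^*h=\hat he^\eta$. Since $d\phi=O(r^{-1})$, we may apply (F3)
to $s_j^*h$ on balls of radius comparable to $r$ in the universal cover. So the
derivatives of $\eta$ of order $l$ are $O(r^{-l})$.

Let $\eta_0$ be the part of $\eta$ which is parallel along the tori; it takes
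values in $i\hh$. By the Poincar\'e inequality on $T$, the difference
$\eta-\eta_0$ and its derivatives decay faster than any power of $r$. The HE
equation then shows that $\Delta\eta_0$ does too. As $\eta_0$ is bounded, it
follows that $d\eta_0=O(r^{-2})$, which is the assertion. \pfend

\subsection{The instanton number}

\begin{lem}\label{charge}
The charge of an instanton is equal to $c_2$ of its extension $E\to Y$.
\end{lem}

\pf By (\ref{energy}), whose proof does not use irreducibility, we may compute
the Chern-Weil integral with $h_0$. Trivialise $\hat E$ smoothly, using the
holomorphic trivialisation of $E_\rho$ and $H_c$-valued functions of
$\vartheta$. The connection form $a$ of $\hat h$ is then abelian and bounded,
with $da=O(r^{-2})$. So its Chern-Simons integral over $\{r=R\}$ tends to zero.
The same holds for $h_0$, whose connection is exponentially close. Thus the
charge is the Chern number of $E$ over $\{r\le R\}$, relative to the boundary
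trivialisation given by $\Theta$.

It remains to see that the relative Chern number over the rest of $Y$ is zero.
There $E$ is given by the cocycle $e^{b_j}\ell_j$, where $b_j$ is holomorphic on
the bidisc. Scaling the $b_j$ to zero deforms the bundle together with its
boundary trivialisation. At the end of the deformation both reduce to $H_c$,
and we can further deform the constants $\ell_j$ to 1. The relative Chern
number is now the degree of a map $T^3\to H_c\subset G_c$, which is zero.
\pfend

\subsection{Completing the proof of theorem \ref{main}}

By theorem \ref{general}, proposition \ref{framed} and lemma \ref{charge}, it
only remains to compare the two notions of stability.

Let $\sigma\ne0$ be a bounded holomorphic section of
$W_\varpi(E)\otimes L_\lambda$ with values in $C_\varpi$. Then $s_j^{-1}\sigma$
has polynomial growth for $h_\rho$. By lemma \ref{flat}, it depends only on
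$\zeta_j$ in flat frames, and it has a parallel limit. This limit is nonzero.
Otherwise, as $g_j$ is bounded, $s_{j+1}^{-1}\sigma$ would tend to zero with
$u_j\to\infty$, although it is independent of $\zeta_j$.

The line spanned by $s_j^{-1}\sigma$ is fixed by one of the regular elements
$\rho(\gamma_1),\rho(\gamma_2)$. The only such lines in $C_\varpi$ are the
finitely many extremal weight lines. So $s_j^{-1}\sigma=\sigma_jv_\nu$ for a
scalar function $\sigma_j$, and $\nu$ is independent of $j$ because
$\ell_j\in H_c$. As the limit is nonzero, $L_\lambda$ is dual to the line
spanned by $v_\nu$ in $W_\varpi(E_\rho)$. Trivialise $L_\lambda$
holomorphically in the corresponding way. Then
\begin{equation}\label{form}
s_j^{-1}\sigma=\sigma_jv_\nu,\qquad
\sigma_j\mbox{ holomorphic on $U_j$ and nonzero on $D_j$}.
\end{equation}
Thus a multiple of $\sigma$ extends the constant section $v_\nu$ to $Y$.
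Moreover (\ref{form}) shows that $|\sigma|_{h_0}$ is comparable to
$r^{\nu(\beta)}$. Hence $\nu(\beta)\le0$, and $E$ is not $\beta$-stable.

Conversely, let $\sigma$ be a section of $W_\varpi(E)$ over $Y$ which extends
$v_\nu$. It is constant along each line on which $E$ is trivial. It lies in
$s_2B_2v_\nu$ along $D_2$ and in $s_4B_4v_\nu$ along $D_4$, since this is true
where these lines meet $D_1$. On $U_1$ and $U_3$, therefore, $s_j^{-1}\sigma$
takes values in $B_2v_\nu\cap B_4v_\nu=\C^*v_\nu$. Exchanging $x$ and $y$, we
get the same on $U_2$ and $U_4$. So (\ref{form}) holds, and $\sigma$ takes
values in $C_\varpi$ everywhere, by analytic continuation. After twisting by
$L_\lambda$ as before, its norm is comparable to $r^{\nu(\beta)}$. If
$\nu(\beta)\le0$, the pair is not stable.

Finally, the limits of the $\sigma_jv_\nu$ form a nonzero parallel section of
$W_\varpi(\hat E)\otimes L_\lambda$. This forces $t^\nu=1$, which proves the last
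assertion of the theorem. \pfend

%--------------------------------------------------------------------

\section{ADHM data and existence}\label{adhm}

For $G=SU(n)$, the points of $\MM_k$ are the $GL_k(\C)$-orbits of
{\em regular ADHM data} \cite{D1}. These are $k\times k$ matrices $M_1,M_2$ and
maps $P:\C^n\to\C^k$, $Q:\C^k\to\C^n$ with $[M_1,M_2]+PQ=0$. One requires that no
proper subspace invariant under $M_1,M_2$ contains the image of $P$, and that
no nonzero one lies in the kernel of $Q$.

\begin{cor}
For $G=SU(n)$, the set $\mu^{-1}(t)$ in theorem \ref{main} consists of the
orbits of regular ADHM data such that $M_1$ and $M_2$ are invertible and
$1+Q(M_1M_2)^{-1}P$ has the same leading principal minors as $t$.
\end{cor}

\pf Put $z_1=1/x$ and $z_2=1/y$. The bundle is the cohomology of the monad
$\C^k\to\C^k\oplus\C^k\oplus\C^n\to\C^k$ with maps $(M_1-z_1,M_2-z_2,Q)^T$ and
$(z_2-M_2,M_1-z_1,P)$. It is trivial on the line $z_j=0$ exactly when $M_j$ is
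invertible. In that case
\[ f_3v=(0,-M_1^{-1}Pv,v),\qquad f_4v'=(M_2^{-1}Pv',0,v'). \]
At the origin these agree modulo the image of the first map precisely when
$v'=v+Q(M_1M_2)^{-1}Pv$. So $\hol(E)=1+Q(M_1M_2)^{-1}P$. Taking $B$ upper
triangular, $\mu(E)$ is determined by the leading principal minors. \pfend

For example, take $n=2$, $k=1$ and $t\ne1$. Then $(M_1,M_2)$ determines $(P,Q)$
up to $\C^*\times H_c$. We get $\C^*\times\C^*\simeq T\times\C$, whose points
may be thought of as the positions of the instanton.

\begin{cor}
Let $G$ be simple and simply connected, and let $k\ge1$. For $t$ in a nonempty
Zariski open subset of $H_c$, and for every $\beta$, every torus $T$ and every
generic $\rho$, there exist irreducible instantons with these invariants. They
are parametrised by the quotient of a smooth variety by an action of $H_c$ with
finite stabilisers, and depend on $2(h^\vee k-\rk G)$ complex parameters.
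\end{cor}

\pf By proposition \ref{forward}, an automorphism of a stable pair preserves
its instanton. So stable points have finite stabilisers. By generic smoothness,
it is now enough to show that $\mu$ is a submersion somewhere.

For $SL_2$, take $M_1,M_2$ diagonal with distinct positive entries,
$P=(1,\dots,1)^T(1,0)$ and $Q=(0,1)^T(1,\dots,1)$. These data are regular, and
the holonomy is a nontrivial unipotent element. Extend the structure group by
the $SL_2$ of the highest root. We obtain a point of $\MM_k$ whose holonomy is
not central. Changing the framing moves the holonomy through its whole
conjugacy class.

This class is irreducible, meets $N^-H_cN$, and generates $G_c$. So it contains
an element $m=n_-\mu n_+$ which lies in none of the finitely many proper Levi
subgroups containing $H_c$. Under the variation $bm-mb$, with
$b\in\mathfrak{g}_c$, the logarithmic derivative of $\mu$ is the Cartan
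component of $\Ad(n_-^{-1})b-\Ad(n_+)b$. Suppose that $z\in\hh_c$ is orthogonal
to all these components. Then $\Ad(n_-)z=\Ad(n_+^{-1})z$. The two sides differ
from $z$ by elements of opposite nilpotent subalgebras, so both equal $z$. Thus
$m$ centralises $z$, and $z=0$. \pfend

%--------------------------------------------------------------------

\section{Conclusion}

No Nahm transform was used above, and this is why the gauge group could be
arbitrary. For $SU(n)$ its trace is nevertheless visible. The ADHM equation can
be written
\[ M_2M_1M_2^{-1}M_1^{-1}=1+PQ(M_1M_2)^{-1}, \]
which is the relation between the monodromies of a rank $k$ local system on a
torus with a disc removed. We expect that this is the local system of the Higgs
pair of \cite{J2,M1}, so that the unitary case of theorem \ref{main} could also
be reached through the Nahm transform and \cite{S2}. We have not made this
comparison.

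Theorems \ref{main} and \ref{general} are proved here as bijections of sets. We
have not compared the complex or symplectic structures of the two sides. It is
natural to expect that $\mu$ is a torus-valued moment map, and that the
quotients in theorem \ref{main} are the hyperk\"ahler moduli spaces of
doubly-periodic instantons in a generic complex structure.

\end{document}
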